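\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{condition}{Condition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{S\arabic{lemma}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}

\title{\bf Exact limits of online locally private regression\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the smallest error attainable in high-dimensional regression when observations arrive one at a time and are privatized by their owners. For generalized linear models with Gaussian design, $p$ coefficients and $n=\tau p^2$ users, the minimax risk converges to the solution of a scalar differential equation in $\tau$. This holds at every fixed level of pure or Gaussian local differential privacy. The lower bound covers all sequentially interactive mechanisms and all estimators, with no limit on computation or memory, and it holds with probability tending to one. A one-pass algorithm with $O(p)$ storage attains it, and provides valid confidence intervals although no consistent estimator exists in this regime. For $s$-sparse linear regression we show that the minimax risk is of order $sp/n$, without logarithmic factors, and we identify its exact constant through an optimal stopping problem.
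\end{abstract}

\section{Introduction}

Many data streams are collected from people who do not trust the collector. Under local differential privacy (LDP), each person randomizes a record before releasing it. In an online study, the randomization may depend on what earlier participants have released. Xie et al.\ (2025) developed estimation and inference for this setting. They add Gaussian noise to bounded stochastic gradients, prove a functional central limit theorem in fixed dimension, and name high-dimensional sparse models as a first direction for further work. Their covariance formula gives the cost of privacy for one procedure. It leaves open how much of that cost is unavoidable, and which procedure pays the least.

Two lines of work address this question. The first gives minimax rates up to constants; see Duchi et al.\ (2018), Duchi and Rogers (2019) and Barnes et al.\ (2020). It shows that local privacy typically divides the sample size by the dimension, so that learning $p$ coefficients takes on the order of $p^2$ users. The second gives exact constants in fixed dimension or within restricted classes of procedures. Steinberger (2024) developed an efficiency theory for regular parametric models, and Kalinin and Steinberger (2024) solved the scalar Gaussian mean problem at high privacy. Asi et al.\ (2022) found the best unbiased non-interactive mechanism for the mean of unit vectors. Efficiency theory relies on a consistent pilot estimator, which does not exist when $n\asymp p^2$.

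For sparse regression even the rate has been unsettled. Following Wang and Xu (2019), Zhu et al.\ (2024) bounded the interactive squared error for sub-Gaussian designs between $sp/(n\varepsilon^2)$ and $s^2p/(n\varepsilon^2)$, up to logarithms. Zhang et al.\ (2026) still report this gap. For the simpler problem of sparse mean estimation, Acharya et al.\ (2022) showed that interaction removes a logarithmic factor.

Exact high-dimensional asymptotics are available in neighbouring settings. Barbier et al.\ (2019) computed the Bayes risk of generalized linear models without privacy. Dwork et al.\ (2024) and Bombari et al.\ (2025) computed the risk of particular centrally private algorithms. Kinouchi and Caticha (1992) and Opper (1996) derived differential equations for optimal non-private online learning within classes of update rules, and Celentano et al.\ (2020) proved exact lower bounds for first-order methods. Our equation is a private counterpart of those online learning curves. The main difficulty is to prove it optimal when the mechanisms and the estimator are arbitrary. To our knowledge, no exact high-dimensional minimax risk was previously known for locally private regression. Our contributions are the following.
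\begin{enumerate}
\item We find the limiting minimax risk for every smooth generalized linear model with Gaussian design that meets a nondegeneracy condition, at every privacy level and every value of $n/p^2$ (Theorem~\ref{main}). We also find the limit without interaction, and thus the exact gain from online collection.
\item We give a one-pass algorithm that attains the limit, together with confidence intervals that use no further privacy budget (Theorems~\ref{alg} and~\ref{clt}).
\item For sparse linear regression with Gaussian design, we close the gap in the rate and determine the constant (Theorem~\ref{sparse}).
\end{enumerate}

Section~\ref{prelim} defines the protocols and the relevant measure of information. Section~\ref{method} presents the algorithm and the matching lower bound. Section~\ref{infer} treats inference, Section~\ref{appl} treats sparsity, and Section~\ref{disc} discusses the scope of the results. The proofs are in the Supplementary Material, which follows the main text.

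\section{Preliminaries}\label{prelim}

We write $|a|$, $\|a\|_\infty$ and $\|a\|_0$ for the Euclidean norm, the largest absolute entry and the number of nonzero entries of a vector. The Frobenius norm of a matrix or tensor is $\|\cdot\|_F$. For an index set $B$, the vectors $a_B$ and $a_{-B}$ hold the coordinates inside and outside $B$. The letter $N$ denotes a standard normal variable independent of everything else, and $\Phi$ is its distribution function. The constants $c,C>0$ may change from line to line and never depend on the dimension or the protocol. All spaces are standard Borel.

\subsection{Local privacy and private information}

\begin{definition}[Private channel]
A Markov kernel $Q$ is $\varepsilon$-LDP if $Q(h\mid v')\le e^\varepsilon Q(h\mid v)$ for all inputs $v,v'$ and all tests $0\le h\le1$. It is locally $\mu$-GDP (Dong et al., 2022) if instead $Q(h\mid v')\le\Phi[\Phi^{-1}\{Q(h\mid v)\}+\mu]$.
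\end{definition}

We fix one of these notions and its level, and call such channels \emph{private}. Both right-hand sides are concave in $Q(h\mid v)$. Hence privacy is preserved by randomized processing of the input or the output, and by choosing the channel at random.

\begin{definition}[Private information]
For a square-integrable random variable $g$, let
\[
\kappa(g)=\sup_{d\ge1}\ \sup_Q\ E\big|E(gG\mid Z)\big|^2,
\]
where $G\sim\N(0,I_d)$ is independent of $g$, and $Z$ is the output of a private channel $Q$ applied to $(G,g)$. Put $\kappa_0=\kappa(N)$.
\end{definition}

Thus $\kappa(g)$ is the largest trace of Fisher information that a private message retains from an observation with score $gG$. It depends only on the law of $g$ and on the privacy constraint.

\begin{proposition}\label{kappa}
\emph{(a)} We have $\kappa(tg)=t^2\kappa(g)$ and $c(E|g|)^2\le\kappa(g)\le CEg^2$. Conditional expectation does not increase $\kappa$, and $\sqrt\kappa$ is Lipschitz on $L^2$.

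\emph{(b)} Uniformly in $g$, as the budget tends to zero,
\[
\kappa(g)=\{1+O(\varepsilon)\}\frac{\varepsilon^2}{2\pi}(E|g|)^2\quad(\varepsilon\text{-LDP}),\qquad
\kappa(g)=\{1+O(\mu)\}\frac{\mu^2}{4}(E|g|)^2\quad(\mu\text{-GDP}).
\]
\end{proposition}

The values in (b) are achieved by randomized response on $\sign(gG_1)$ and, for large $d$, by the Gaussian mechanism on $\sign(g)G/|G|$.

\subsection{Problem formulation}

User $k=1,\dots,n$ holds an independent copy $(x_k,y_k)$ of $(x,y)$, where
\[
x\sim\N(0,I_p),\qquad y\mid x\sim f(\cdot\mid\theta^\top x).
\]
Here $f$ is a known density with respect to a $\sigma$-finite measure $dy$. A known design covariance reduces to this case by whitening, with prediction error as the loss. We first take the signal strength $|\theta|=r>0$ to be known. Example~\ref{lin} removes this assumption for linear regression.

A \emph{protocol} starts with a public random seed $Z_0$. User $k$ then releases $Z_k$ through a private channel on $(x_k,y_k)$, which may depend arbitrarily on $Z_{<k}=(Z_0,\dots,Z_{k-1})$. This is the sequentially interactive model, and it contains every one-pass locally private algorithm. The protocol is \emph{non-interactive} if the channels depend only on $Z_0$. An estimator is any function of $Z_{\le n}$. We study
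\[
\mathcal R_{n,p}=\inf_{\text{protocol},\,\hat\theta}\ \sup_{|\theta|=r}E_\theta|\hat\theta-\theta|^2,\qquad n=\lfloor\tau p^2\rfloor,\quad p\to\infty,
\]
with $\tau>0$ fixed.

\section{Methodology}\label{method}

Write $f_j=\partial^jf(y\mid u)/\partial u^j$.

\begin{condition}\label{c1}
The density $f(y\mid u)$ is positive and three times continuously differentiable in $u$. For $0\le j\le3$ we have $\sup_u\int f_j^2/f\,dy<\infty$ and $|f_j(y\mid u)|\le F(y)e^{|u|}$, where $F$ is integrable.
\end{condition}

\begin{condition}\label{c2}
If $U\sim\N(0,r^2)$ and $Y\sim f(\cdot\mid U)$, then $E(U\mid Y)$ is not almost surely zero.
\end{condition}

Suppose that the analyst has learned all of $\theta$ except for a part of squared length $\delta\in[0,r^2]$. The index then splits as $U=W+\sqrt\delta N$, where $W\sim\N(0,r^2-\delta)$ is the part that a user can compute. With $Y\sim f(\cdot\mid U)$, define
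\[
g_\delta=E\{(f_1/f)(Y\mid U)\mid W,Y\},\qquad \Psi(\delta)=\kappa(g_\delta).
\]
The function $\Psi$ is positive, continuous and nonincreasing (Section~\ref{s1}). Define $\Delta(\tau)\in(0,r^2)$ by
\begin{equation}\label{curve}
\int_{\Delta(\tau)}^{r^2}\frac{d\delta}{\delta^2\Psi(\delta)}=\tau,
\qquad\text{that is,}\qquad \frac{d}{d\tau}\frac1\Delta=\Psi(\Delta),\quad\Delta(0)=r^2 .
\end{equation}

Our algorithm follows an Euler scheme for (\ref{curve}). Fix a number of phases $K$ and a tolerance $\eta\in(0,1)$. Put $A_0=0$ and
\[
\Delta_l=(r^{-2}+A_l)^{-1},\qquad \psi_l=(1-\eta)\Psi(\Delta_{l-1}),\qquad A_l=A_{l-1}+\tau\psi_l/K .
\]
Phase $l$ uses a nearly optimal channel $Q_l$ for $\kappa(g_{\Delta_{l-1}})$, symmetrized and rescaled as in Lemma~\ref{block}. Its output is a bounded vector in $\R^{d_l}$. Neither $d_l$ nor $Q_l$ depends on $p$.

\begin{enumerate}
\item Change coordinates by public random signs followed by the discrete cosine transform, an orthogonal matrix with entries at most $\sqrt{2/p}$ in absolute value. Set $\tilde\theta=0$.
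\item At the start of phase $l$, store $b=\tilde\theta$. Split the coordinates into blocks of size $d_l$, padding the last block with artificial covariates whose coefficients are zero. Divide the next $\lfloor n/K\rfloor$ users equally among the blocks, ignoring the remainder.
\item A user assigned to block $B$ computes $w=b_{-B}^\top x_{-B}/|b_{-B}|$, or draws $w\sim\N(0,1)$ if $b_{-B}=0$. The user releases $Z\sim Q_l(\cdot\mid x_B,w,y)$, and the analyst updates
\begin{equation}\label{update}
\tilde\theta_B\leftarrow\tilde\theta_B-\gamma\circ(\tilde\theta_B-Z).
\end{equation}
The product is coordinatewise. A message in phase $l$ has weight $\psi_l$, and the step size $\gamma_j$ is this weight divided by the total weight received so far for coordinate $j$.
\item Return to the original coordinates. Report $\tilde\theta$, and the projection $\hat\theta$ of $A_K\Delta_K\tilde\theta$ onto the ball of radius $r$.
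\end{enumerate}

Each user sends one private message, so the whole trajectory may be published. The analyst stores $O(p)$ numbers.

\begin{theorem}\label{alg}
Under Conditions \ref{c1}--\ref{c2}, for every sequence of parameters with $|\theta|=r+O(p^{-1/2})$, we have $|\hat\theta-\theta|^2\to\Delta_K$ in probability. Moreover, $\Delta_K\to\Delta(\tau)$ as $K\to\infty$ and $\eta\to0$.
\end{theorem}

Our main result is that no protocol does better, even with small probability.

\begin{theorem}[Exact minimax risk]\label{main}
Assume Conditions \ref{c1}--\ref{c2}, and let $n=\lfloor\tau p^2\rfloor$.
\begin{enumerate}
\item[\emph{(a)}] If $\theta$ is uniform on the sphere of radius $r$, then for every $t<\Delta(\tau)$,
\[
\sup_{\mathrm{protocol},\,\hat\theta}\Pr(|\hat\theta-\theta|^2\le t)\to0 .
\]
\item[\emph{(b)}] $\mathcal R_{n,p}\to\Delta(\tau)$.
\item[\emph{(c)}] The minimax risk over non-interactive protocols tends to $\{r^{-2}+\tau\Psi(r^2)\}^{-1}$.
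\end{enumerate}
\end{theorem}

The usual argument bounds the trace of the Fisher information and applies the van Trees inequality (Barnes et al., 2020). It cannot give (a), for three reasons. First, it allows the channel to be tuned to the true $\theta$, which replaces $\Psi(\Delta)$ by $\Psi(0)$. Second, it counts information about a few scalars, such as the length of the current error, that do not help to locate $\theta$. Third, it controls only expectations, and the nonlinear equation (\ref{curve}) needs control along each path. We handle the first two points by revealing finitely many projections of $\theta$, chosen from the posterior. We handle the third by integration by parts on the spheres that remain.

\begin{example}[Linear regression]\label{lin}
Let $y=\theta^\top x+\sigma N$ with known $\sigma>0$. Then $\Psi(\delta)=\kappa_0/(\sigma^2+\delta)$, and $\Delta=\Delta(\tau)$ solves
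\begin{equation}\label{linear}
\sigma^2\Big(\frac1\Delta-\frac1{r^2}\Big)+\log\frac{r^2}{\Delta}=\kappa_0\tau .
\end{equation}
The same limit holds over the ball $|\theta|\le r$ (Section~\ref{s2}). At high privacy, $\kappa_0\sim\varepsilon^2/\pi^2$ or $\kappa_0\sim\mu^2/(2\pi)$. As $\sigma\to0$, the optimal risk becomes $r^2e^{-\kappa_0\tau}$, while the optimal non-interactive risk becomes $r^2/(1+\kappa_0\tau)$.
\end{example}

For large $\tau$, (\ref{linear}) gives a risk close to $\sigma^2p^2/(\kappa_0n)$. For comparison, consider the Huber loss with threshold $c$ and weight $\min(1,2/|x|^2)$ in Example~1 of Xie et al.\ (2025). Under our design its population Hessian is at most $(2/p)I$. The limiting covariance in their Corollary~1 therefore has trace at least $2c^2p^3/\mu^2$, which is larger by a factor of order $p$.

\begin{example}[Logistic and probit regression]
Let $\Pr(y=1\mid x)=\pi(\theta^\top x)$, where $\pi$ is the logistic or normal distribution function. Then $E|g_\delta|=2E\pi'(U)$ for every $\delta$. Under $\mu$-GDP, $\Psi(\delta)=\{1+O(\mu)\}\mu^2\{E\pi'(U)\}^2$ is nearly constant. In contrast with linear regression, interaction saves only a fraction $O(\mu)$ of the users.
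\end{example}

\begin{example}[Heavy-tailed noise]
Let $y-\theta^\top x$ have a Student $t$ law, and let $h_\delta$ be the density of its convolution with $\N(0,\delta)$. Both conditions hold, and $E|g_\delta|=2h_\delta(0)$. Under $\mu$-GDP, $\Psi(\delta)=\{1+O(\mu)\}\mu^2h_\delta(0)^2$.
\end{example}

\section{Online private inference}\label{infer}

Theorem~\ref{main} rules out consistent estimation when $n\asymp p^2$. The unshrunk iterate nevertheless has Gaussian errors with a known variance.

\begin{theorem}\label{clt}
In the setting of Theorem~\ref{alg}, for every sequence of unit vectors $a$ with $a^\top\theta\to0$,
\[
\sqrt{pA_K}\;a^\top(\tilde\theta-\theta)\stackrel{D}{\to}\N(0,1).
\]
\end{theorem}

This gives a test of $a^\top\theta=0$ for any contrast. At most $|\theta|^2/t^2$ coordinates of $\theta$ exceed $t$ in absolute value, so it also gives part (a) of the following corollary.

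\begin{corollary}\label{ci}
\emph{(a)} The intervals $\tilde\theta_j\pm\Phi^{-1}(1-\alpha_0/2)/\sqrt{pA_K}$ have coverage tending to $1-\alpha_0$ whenever $\theta_j\to0$. Their average coverage over $j=1,\dots,p$ tends to $1-\alpha_0$.

\emph{(b)} Let $\theta$ be uniform on the sphere. Suppose that some protocol yields an estimator $\check\theta$ with $\theta^\top(\check\theta-\theta)\to0$ and $|\check\theta-\theta|^2\to v$ in probability. Then $v\ge\{\Delta(\tau)^{-1}-r^{-2}\}^{-1}$.
\end{corollary}

Part (b) follows by applying Theorem~\ref{main}(a) to $r^2\check\theta/(r^2+v)$, whose loss tends to $r^2v/(r^2+v)$. The bound in (b) is the limit of $1/A_K$. Hence the intervals approach the smallest average variance available to asymptotically unbiased estimators.

\section{Application to sparse regression}\label{appl}

Consider $y=\theta^\top x+\sigma N$, where $\theta$ and $\sigma$ are unknown. Let $\mathcal R_{n,p,s}$ be the minimax squared error, over all protocols, for the class
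\[
\|\theta\|_0\le s,\qquad|\theta|\le r,\qquad0\le\sigma\le\sigma_0 .
\]
Under $P_a$, let $(W_t)$ be a Brownian motion with drift $a$. Define
\begin{equation}\label{cstar}
C_*=\inf_{T:\,E_0T\le1}\ \sup_{a\in\R}\ a^2P_a(T<\infty),
\end{equation}
where $T$ ranges over randomized stopping times. Stopping represents discarding a coordinate. The constraint limits the effort spent on null coordinates, and the objective is the loss from discarding a signal.

\begin{theorem}[Exact sparse risk]\label{sparse}
Fix $r,\sigma_0>0$. If $s\to\infty$, $s/p\to0$ and $n/(sp)\to\infty$, then
\[
\mathcal R_{n,p,s}=\{C_*+o(1)\}\,\frac{\sigma_0^2\,sp}{\kappa_0\,n},\qquad\text{and}\qquad\frac2e\le C_*\le\frac4e .
\]
If the coefficients are known to be nonnegative, the formula holds with $2/e$ in place of $C_*$.
\end{theorem}

The optimal protocol monitors each coordinate with the block channel of Section~\ref{method} and stops querying it at time $T$. The use of sequential tests for sparse recovery comes from adaptive sensing; see Haupt et al.\ (2011) and Malloy and Nowak (2014). Arias-Castro et al.\ (2013) proved the corresponding lower bound for that problem up to a constant.

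\section{Discussion}\label{disc}

In both the dense and the sparse problem, the privacy constraint enters the optimal risk only through $\kappa$. The lower bounds allow unlimited computation, yet they are attained by procedures that average short messages. For general budgets, $\kappa$ and its nearly optimal channels are defined by a variational problem that does not involve $n$ or $p$. We have evaluated it explicitly only at high privacy.

The results use a Gaussian design with known covariance, and they assume that each user is contacted once. They do not cover unknown covariances or fully interactive protocols, where the constants may differ. Condition~\ref{c2} excludes symmetric models such as phase retrieval. The exact sparse risk when $n\asymp sp$ or $s\asymp p$ also remains to be found.

\appendix
\renewcommand{\thesection}{S\arabic{section}}
\section*{Supplementary Material}

\section{Properties of private channels}\label{s1}

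Let $L=d(QP)/d(QP')$ for a private channel $Q$ and any two input laws. Under $\varepsilon$-LDP, $e^{-\varepsilon}\le L\le e^\varepsilon$. Under $\mu$-GDP, Blackwell's theorem shows that the pair $(QP',QP)$ is a randomization of $(\N(0,1),\N(\mu,1))$; see Dong et al.\ (2022). Hence
\begin{equation}\label{blackwell}
E_{QP'}h(L)\le Eh(e^{\mu N-\mu^2/2})\quad\text{for every convex }h .
\end{equation}
Let $Q_0$ be the output law at one fixed input, and let $q_z(v)$ be the density of $Q(\cdot\mid v)$ with respect to $Q_0$.

\begin{lemma}\label{mom}
Let $P$ be any input law and $m(z)=\int q_z\,dP$. Under $Q_0$, every moment of $m$, $1/m$ and $\|q_z\|_{L^2(P)}$ is bounded in terms of its order and the privacy level. If $h$ is a vector-valued function of the input with $Ehh^\top\preceq I$, then $|E(h\mid Z=z)|\le\|q_z\|_{L^2(P)}/m(z)$. In particular, all moments of $|E(h\mid Z)|$ are bounded independently of the dimension of $h$.
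\end{lemma}

\begin{proof}
The bounds on $L$ control all positive and negative moments of $m$ and of each $q_z(v)$. Jensen's inequality then controls $\|q_z\|_{L^2(P)}$. For a unit vector $u$, the Cauchy--Schwarz inequality gives $|\int u^\top h\,q_z\,dP|\le\|q_z\|_{L^2(P)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{kappa}]
Homogeneity is clear, and Lemma~\ref{mom} gives the upper bound in (a). The supremum is unchanged if the channel also sees a variable $\zeta$ with $(g,\zeta)$ independent of $G$, because it could simulate $\zeta$ from $g$. This proves the claim about conditional expectations. It also shows that $\sqrt\kappa$ is subadditive, and hence Lipschitz. For a private output $Z\in\R^d$,
\begin{equation}\label{cs}
\kappa(g)\ge(E\,gG^\top Z)^2/E|Z|^2 .
\end{equation}
Under $\varepsilon$-LDP, randomized response on $\sign(gG_1)$ gives $\kappa(g)\ge\tanh^2(\varepsilon/2)(2/\pi)(E|g|)^2$. Under $\mu$-GDP, take $Z=(\mu/2)\sign(g)G/|G|+\N(0,I_d)$ and let $d\to\infty$. This gives $\kappa(g)\ge\mu^2(E|g|)^2/4$. Only the upper bounds in (b) remain.

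Let $\ell_z=q_z/m(z)$. Under $\varepsilon$-LDP, its values lie in an interval of length at most $e^\varepsilon-1$. For a unit vector $u$, the variable $g\,u^\top G$ is centered. Therefore $|E(g\,u^\top G\,\ell_z)|\le\frac12(e^\varepsilon-1)\sqrt{2/\pi}\,E|g|$, as required.

Under $\mu$-GDP, put $v=(G,g)$, $\bar v=(-G,g)$ and $D_z(v)=\{\ell_z(v)-\ell_z(\bar v)\}/2$. Then $E(gG\mid Z=z)=E(gGD_z)$. Bessel's inequality in $G$ and Minkowski's inequality in $g$ yield
\[
E|E(gG\mid Z)|^2\le(E|g|)^2\sup_v\int D_z(v)^2\,d(QP).
\]
With $L=\ell_z(v)/\ell_z(\bar v)$, four times the integral equals $E\{(L-1)^2\ell_z(\bar v)\}$ under $Q(\cdot\mid\bar v)$. Under that law, (\ref{blackwell}) gives $E(L-1)^2\le e^{\mu^2}-1$ and $E(L-1)^4=O(\mu^4)$. Together with $E\ell_z(\bar v)\ge1$, it also gives $E\{\ell_z(\bar v)-1\}^2\le e^{3\mu^2}-1$. The expectation is therefore at most $\mu^2+O(\mu^3)$.
\end{proof}

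To verify the stated properties of $\Psi$, take a Brownian motion $B$ and set $W=B_{r^2-\delta}$ and $U=B_{r^2}$. By the Markov property, $g_\delta$ is the conditional expectation of one square-integrable variable given $Y$ and $(B_t)_{t\le r^2-\delta}$. Hence $\Psi$ is nonincreasing and the family $g_\delta^2$ is uniformly integrable. Also
\[
g_\delta=E_Nf_1(Y\mid W+\sqrt\delta N)\big/E_Nf(Y\mid W+\sqrt\delta N)
\]
is almost surely continuous in $\delta$, so $\Psi$ is continuous. Gaussian integration by parts gives $g_{r^2}=E(U\mid Y)/r^2$. Thus $\Psi\ge\Psi(r^2)>0$ by Condition~\ref{c2}.

\section{Proofs of Theorems \ref{alg} and \ref{clt}}\label{s2}

Let $G\sim\N(0,I_d)$ and $w\sim\N(0,1)$ be independent, and consider the block model
\begin{equation}\label{bm}
y\sim f(\cdot\mid t^\top G+\alpha w+\beta N),\qquad t\in\R^d .
\end{equation}

\begin{lemma}\label{block}
Let $0<\psi<\Psi(\delta)$, $\alpha_0=\sqrt{r^2-\delta}$ and $\beta_0=\sqrt\delta$. There are $d$ and a private channel on $(G,w,y)$, with bounded output $Z\in\R^d$, such that under (\ref{bm})
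\[
EZ_j=t_j\{c(\alpha,\beta)+O(|t|^2)\},\qquad
\mathrm{Cov}(Z)=\frac d\psi I_d+O(|t|+|\alpha-\alpha_0|+|\beta-\beta_0|).
\]
Here $c(\cdot,\cdot)$ is Lipschitz and $c(\alpha_0,\beta_0)=1$.
\end{lemma}

\begin{proof}
Work first at $(t,\alpha,\beta)=(0,\alpha_0,\beta_0)$, where $g=g_\delta$ is a function of $(w,y)$. Choose a channel whose value in the definition of $\kappa(g)$ exceeds $\psi$, and replace its output by the conditional mean of $gG$. The ratio in (\ref{cs}) then exceeds $\psi$, and it still does after truncation at a high level. Add bounded independent centered noise to make the ratio equal to $\psi$.

Next apply the channel to $(OG,w,y)$, where $O$ is a uniform signed permutation, and multiply the output by $O^\top$. This preserves the ratio and makes the channel equivariant. Rescale so that $E\,gG^\top Z=d$. By symmetry, $EZ=0$, $E\,gG_jZ_j=1$ and $EZZ^\top=(d/\psi)I_d$.

Since $Z$ is bounded and $\sup_u\int|f_j|\,dy<\infty$, the first two moments of $Z$ have bounded derivatives up to order three in $(t,\alpha,\beta)$. By equivariance, $EZ_j$ is odd in $t_j$ and even in the other coordinates. Hence $\partial EZ_j/\partial t_j$ is even in $t$, and equals $c(\alpha,\beta)+O(|t|^2)$. At the base point this derivative is $E\,gG_jZ_j=1$. Integrating in $t_j$ finishes the proof.
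\end{proof}

The channel $Q_l$ is the one given by this lemma for $(\delta,\psi)=(\Delta_{l-1},\psi_l)$. We work in the transformed coordinates, where Hoeffding's inequality gives $\|\theta\|_\infty^2=O_P(\log p/p)$. Put $h=\tau/K$, and let $\bar Z_l\in\R^p$ collect the block averages in phase $l$. By (\ref{update}), the iterate after that phase is
\[
b_l=A_l^{-1}\sum_{i\le l}h\psi_i\bar Z_i .
\]
We prove by induction that, for $l\ge1$,
\begin{equation}\label{ind}
b_l^\top\theta=r^2+O_P(p^{-1/2}),\quad|b_l|^2=r^2+A_l^{-1}+O_P(p^{-1/2}),\quad\|b_l\|_\infty^2=O_P(\log p/p).
\end{equation}

Condition on the past of phase $l$ and write $b=b_{l-1}$. The users of block $B$ follow (\ref{bm}) with
\[
t=\theta_B,\qquad\alpha_B=\theta_{-B}^\top b_{-B}/|b_{-B}|,\qquad\beta_B^2=|\theta_{-B}|^2-\alpha_B^2,
\]
where $\alpha_B=0$ in the first phase. Uniformly in $B$, the pair $(\alpha_B,\beta_B)$ is within $O_P(\log p/p)$ of the pair computed from the full vectors. By (\ref{ind}), the latter is within $O_P(p^{-1/2})$ of $(\sqrt{r^2-\Delta_{l-1}},\sqrt{\Delta_{l-1}})$. Lemma~\ref{block} gives
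\begin{equation}\label{exp}
\bar Z_l=c_l\theta+\zeta_l+\rho_l,\qquad c_l=1+O_P(p^{-1/2}),\qquad|\rho_l|=O_P(\log p/p),
\end{equation}
where $c_l$ is a scalar and $\zeta_l$ is conditionally centered with independent blocks. Each block of $\zeta_l$ averages $hpd_l+O(1)$ bounded independent vectors. Its covariance is $(ph\psi_l)^{-1}\{I+O(|\theta_B|)+O_P(p^{-1/2})\}$.

The average of $|\theta_B|$ over blocks is $O(p^{-1/2})$. Chebyshev's inequality therefore gives $|\zeta_l|^2=(h\psi_l)^{-1}+O_P(p^{-1/2})$, and shows that $\zeta_l^\top\theta$ and $\zeta_l^\top b$ are $O_P(p^{-1/2})$. Hoeffding's inequality gives $\|\zeta_l\|_\infty^2=O_P(\log p/p)$. These estimates prove (\ref{ind}).

It follows that $|A_K\Delta_Kb_K-\theta|^2\to\Delta_K$ and $|A_K\Delta_Kb_K|^2\to r^2-\Delta_K$, so the final projection is inactive with probability tending to one. The equation $A'=\Psi\{1/(r^{-2}+A)\}$ has a bounded, continuous and positive right-hand side. Its solution is unique by separation of variables, so the Euler scheme converges to it. This proves Theorem~\ref{alg}.

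If $a^\top\theta\to0$, then (\ref{exp}) gives $\sqrt p\,a^\top(\bar Z_l-\theta)=\sqrt p\,a^\top\zeta_l+o_P(1)$. Given the past, the leading term is a sum of independent variables of size $O(p^{-1/2})$, with total variance tending to $(h\psi_l)^{-1}$. Applying Lindeberg's theorem phase by phase gives independent normal limits. Their weighted sum has variance $1/A_K$, which proves Theorem~\ref{clt}. \qed

\medskip
\noindent\emph{The ball in Example~\ref{lin}.} The lower bound is inherited from the sphere. For the upper bound, note that randomized rounding and randomized response release any statistic in $[-1,1]$ as a bounded unbiased private message. Let $\lceil p^{3/2}\rceil$ users release $\cos y$, whose mean is $\exp\{-(\sigma^2+|\theta|^2)/2\}$. This gives $\hat v\in[0,r^2]$ with $\hat v=|\theta|^2+O_P(p^{-3/4})$. Each later user draws an extra covariate $x_0\sim\N(0,1)$ and adds $(r^2-\hat v)^{1/2}x_0$ to the response. Theorem~\ref{alg} applies to the enlarged model with any smaller value of $\tau$.

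\section{Proof of Theorem \ref{main}}\label{s3}

For a private channel on $(x,y)$, let $m_\theta(z)=E_\theta q_z(x,y)$. By Condition~\ref{c1} and dominated convergence, this is three times continuously differentiable in $\theta$ for almost every $z$. Define
\[
\varphi=E_\theta(xf_1/f\mid Z),\qquad\xi=E_\theta(f_2/f\mid Z),\qquad R=E_\theta\{(xx^\top-I)f_2/f\mid Z\},
\]
with $f,f_1,f_2$ evaluated at $(y\mid\theta^\top x)$. Then
\begin{equation}\label{hess}
\nabla\log m_\theta=\varphi,\qquad\nabla^2\log m_\theta=\xi I+R-\varphi\varphi^\top .
\end{equation}
The variables $\varphi,\xi,R$ are centered. By Lemma~\ref{mom}, all moments of $|\varphi|$, $|\xi|$ and $\|R\|_F$ are bounded. For $R$ we use $E\langle M,xx^\top-I\rangle^2\le2\|M\|_F^2$.

\subsection{A channel cannot be tuned to an unknown direction}

The next lemma uses Hermite expansions in the manner of statistical query lower bounds, such as those of Diakonikolas et al.\ (2017).

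\begin{lemma}\label{dec}
Let $V\subset\R^p$ be a subspace, and let $P$ be the projection onto $V^\perp$. Let $\theta=\theta_V+\omega$ have norm $r$, where $\theta_V\in V$ is fixed and $\omega\in V^\perp$ is random, with $|\omega|=\varrho>0$ and $E\omega\omega^\top\preceq\gamma I$. For a fixed private channel put $\tilde\varphi=P(\varphi-\xi\theta)$. There is a function $\bar\varphi(Z)$, determined by the channel, $V$ and $\theta_V$, such that
\[
E|\bar\varphi|^4\le C,\qquad E|\tilde\varphi-\bar\varphi|^2\le C\sqrt\gamma,\qquad
E\{E(|\tilde\varphi|^2\mid\theta)-\Psi(\varrho^2)\}_+\le C\sqrt\gamma .
\]
\end{lemma}

\begin{proof}
Put $X=Px$ and $W=\theta_V^\top x$. Consider the surrogate model $y\sim f(\cdot\mid W+\varrho N)$, in which $X$ is independent of $(x-X,y)$. Let $\bar m$ be the density of the message in this model, and let $\bar\varphi$ be the conditional mean of $g_{\varrho^2}X$ given the message. By the definition of $\kappa$,
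\begin{equation}\label{sur}
\int|\bar\varphi|^2\bar m\,dQ_0\le\Psi(\varrho^2).
\end{equation}

Let $u=\omega/\varrho$. Let $H_j$ be the Hermite tensors on $V^\perp$ and $\mathrm{He}_j$ the scalar Hermite polynomials. For a square-integrable $q(X)$, the tensors $q_j=E\{q(X)H_j(X)\}$ satisfy $\sum_j\|q_j\|_F^2/j!=\|q\|^2$, where $\|\cdot\|$ is the Gaussian $L^2$ norm. For $h=\sum_jh_j\mathrm{He}_j/j!$ we have $\|h'\|^2=\sum_{j\ge1}h_j^2/(j-1)!$. The Hermite recursion gives
\begin{align*}
E_X\{q\,h(u^\top X)\}-h_0E_Xq&=\sum_{j\ge1}h_j\,q_j[u^{\otimes j}]/j!,\\
E_X[q\{Xh(u^\top X)-uh'(u^\top X)\}]-h_0E_X(qX)&=\sum_{j\ge1}h_j\,q_{j+1}[u^{\otimes j},\cdot]/j! .
\end{align*}
One contraction with $u$ multiplies the expected squared Frobenius norm by at most $\gamma/\varrho^2$, and further contractions do not increase it. By the Minkowski and Cauchy--Schwarz inequalities, both right-hand sides have $L^2(\omega)$ norm at most $\sqrt{2\gamma}\,\|q\|\|h'\|/\varrho$.

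Fix $z$, $y$ and $x-X$, and take $q=q_z$. Use the first identity with $h(t)=f(y\mid W+\varrho t)$ and the second with $h(t)=f_1(y\mid W+\varrho t)$. In both cases $\|h'\|/\varrho\le CF(y)e^{|W|}$. After integration over $y$ and $x-X$, the left-hand sides become $m_\theta-\bar m$ and $m_\theta\tilde\varphi-\bar m\bar\varphi$. Minkowski's inequality and Lemma~\ref{mom} yield
\begin{equation}\label{close}
E_\omega\int\big(|m_\theta-\bar m|^2+|m_\theta\tilde\varphi-\bar m\bar\varphi|^2\big)\,dQ_0\le C\gamma .
\end{equation}
Both $m_\theta|\tilde\varphi-\bar\varphi|^2$ and $\big|m_\theta|\tilde\varphi|^2-\bar m|\bar\varphi|^2\big|$ are at most
\[
2\big(|m_\theta\tilde\varphi-\bar m\bar\varphi|+|\bar\varphi||m_\theta-\bar m|\big)(|\tilde\varphi|+|\bar\varphi|).
\]
By Lemma~\ref{mom}, all moments of $m_\theta$, $|\tilde\varphi|$ and $|\bar\varphi|$ under $Q_0$ are bounded. The three claims now follow from (\ref{sur}), (\ref{close}) and the Cauchy--Schwarz inequality.
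\end{proof}

\subsection{The lower bound}

Let $\theta$ be uniform on the sphere and fix a protocol. Fix $\eta>0$ and an integer $K$, and let $p$ be large. Constants $C$ may depend on $\eta$ but not on $K$. The terms $O_K(\cdot)$ and $o(1)$ refer to $p\to\infty$ with $K$ fixed, and are uniform over protocols.

\medskip
\noindent\emph{Step 1: revealing directions.} Put $n_i=\lfloor\min(i,K)n/K\rfloor$ for $0\le i\le2K$. Phase $i$ consists of the users $n_{i-1}<k\le n_i$, so the last $K$ phases are empty. Write $i(k)$ for the phase of user $k$.

Start from $\omega_0=\theta$ and $V_0=\{0\}$. Recursively, let $\F_i^-=\sigma(Z_{\le n_i},c_1,\dots,c_{i-1})$. Choose measurably a top unit eigenvector $e_i\in V_{i-1}^\perp$ of $E(\omega_{i-1}\omega_{i-1}^\top\mid\F_i^-)$, with eigenvalue $\lambda_i$. Set
\[
c_i=e_i^\top\theta,\quad\omega_i=\omega_{i-1}-c_ie_i,\quad V_i=V_{i-1}+\R e_i,\quad\F_i=\F_i^-\vee\sigma(c_i).
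\]
Since $E\lambda_i=Ec_i^2$,
\begin{equation}\label{lam}
\sum_iE\lambda_i\le r^2,\qquad\text{and hence}\qquad\sum_{k\le n}(E\lambda_{i(k)})^{1/2}\le CnK^{-1/2}.
\end{equation}

Let $L_i(\theta)$ be the likelihood of the first $n_i$ messages. Let $\mathbb S_i$ be the sphere, of dimension $p-i-1$, on which $\theta$ lies once its projection onto $V_i$ is fixed. For a fixed transcript, each $e_j$ is a function of $c_1,\dots,c_{j-1}$. Successive disintegration of the uniform measure therefore shows that the posterior has density proportional to $L_i$ on $\mathbb S_{i-1}$ given $\F_i^-$, and on $\mathbb S_i$ given $\F_i$.

Let $\varphi_k,\xi_k,R_k$ be the quantities in (\ref{hess}) for user $k$. They are martingale differences for the filtration $\sigma(\theta,Z_{\le k})$, so their partial sums have $L^2$ norm $O(\sqrt n)=O(p)$. Put
\[
S_i=\sum_{k\le n_i}\varphi_k=\nabla\log L_i,\qquad S_i'=\sum_{k\le n_i}(\varphi_k-\xi_k\theta),
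\]
and let $\tilde\varphi_k$ be the projection of $\varphi_k-\xi_k\theta$ onto $V_{i(k)-1}^\perp$.

For $k$ in phase $i$, apply Lemma~\ref{dec} conditionally on $(Z_{<k},c_1,\dots,c_{i-1})$, with $V=V_{i-1}$. By Jensen's inequality, the top eigenvalue $\gamma$ of the conditional second moment of $\omega_{i-1}$ satisfies $E\gamma\le E\lambda_i$. We obtain an $\F_i^-$-measurable vector $\bar\varphi_k$ with $E|\bar\varphi_k|^4\le C$ and
\begin{equation}\label{use}
E|\tilde\varphi_k-\bar\varphi_k|^2+E\big\{E(|\tilde\varphi_k|^2\mid\theta,Z_{<k})-\Psi(|\omega_{i-1}|^2)\big\}_+\le C(E\lambda_i)^{1/2}.
\end{equation}

Define the precision and the accumulated information by
\[
J_i=|\omega_i|^{-2},\qquad\mathcal A_i=p^{-2}\sum_{j\le i}(n_j-n_{j-1})\Psi(|\omega_{j-1}|^2).
\]
Let $\mathcal B$ be the event that $J_i>r^{-2}+\mathcal A_i+\eta$ for some $i\le2K$. Let $\iota$ be the first such $i$, with $\iota=2K$ outside $\mathcal B$. Then $\{i\le\iota\}$ is determined by $\F_{i-1}$, and
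\[
J_i\le M:=r^{-2}+\tau\Psi(0)+\eta\qquad\text{for }i<\iota .
\]
Steps 2--4 show that $\Pr(\mathcal B)\le CK^{-1/4}+o(1)$.

\medskip
\noindent\emph{Step 2: scores are nearly orthogonal to later residuals.} Let $k$ be in phase $i$, and put $a=\bar\varphi_k$. Then $E(a^\top\omega_{i-1})^2\le E(|a|^2\lambda_i)\le C(E\lambda_i)^{1/2}$. For $j\ge i$, the eigenvector property gives $E(c_j\omega_j\mid\F_j^-)=0$. With $d_j=c_ja^\top e_j$, it follows that
\[
E\{(a^\top\omega_j)^2+d_j^2\mid\F_j^-\}=E\{(a^\top\omega_{j-1})^2\mid\F_j^-\}.
\]
Multiply by $\one\{j\le\iota\}$ and sum over $j\ge i$. This gives $E\one\{i\le\iota\}\{(a^\top\omega_\iota)^2+d_\iota^2\}\le E(a^\top\omega_{i-1})^2$. Since $a^\top\omega_{\iota-1}=a^\top\omega_\iota+d_\iota$, we conclude from (\ref{lam}) and (\ref{use}) that
\begin{equation}\label{orth}
\sum_kE\,\one\{i(k)\le\iota\}\big\{(\tilde\varphi_k^\top\omega_{i(k)-1})^2+(\tilde\varphi_k^\top\omega_{\iota-1})^2+(\tilde\varphi_k^\top\omega_\iota)^2\big\}\le CnK^{-1/2}.
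\end{equation}

\medskip
\noindent\emph{Step 3: the radial score records the precision gained.} We claim that
\begin{equation}\label{radial}
E\left|\frac{\omega_\iota^\top S_\iota'}p+1-\frac{|\omega_\iota|^2}{r^2}\right|\le CK^{-1/4}+o(1).
\end{equation}
Put $Y_i=J_i\omega_i$. Let $\chi$ be smooth on $[0,r^2]$, with $\chi(0)=0$ and $\chi=1$ on $[1/M,r^2]$. Define
\[
v_i=\one\{i\le\iota\}\,\chi(|\omega_i|^2)(Y_{i-1}-Y_i).
\]
On $\{i\le\iota\}$, write $\varrho^2=|\omega_{i-1}|^2\ge1/M$. Then
\[
v_i=h(c_i)\Big(e_i-\frac{c_i\omega_{i-1}}{\varrho^2}\Big),\qquad h(c)=\frac{c\,\chi(\varrho^2-c^2)}{\varrho^2-c^2}.
\]
Given $\F_i^-$, this is a smooth tangent field on $\mathbb S_{i-1}$. It is bounded, has bounded derivatives, and is orthogonal to both $\theta$ and $V_{i-1}$. Its divergence on that sphere is
\begin{align}
\dv v_i&=h'(c_i)(1-c_i^2/\varrho^2)-(p-i)\,c_ih(c_i)/\varrho^2\notag\\
&=-p\,\chi(|\omega_i|^2)(J_i-J_{i-1})+O_K(1).\label{div}
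\end{align}

Let $\zeta_i=v_i^\top S_i+\dv v_i=\dv(L_iv_i)/L_i$. For $i\le j$, integration by parts on $\mathbb S_{j-1}$, given $\F_j^-$, yields $E\zeta_i\zeta_j=-E\,v_j^\top\nabla\zeta_i$. Differentiating $v_i$ contributes $O(E|S_i|)=O(p)$ to this expression. Differentiating the first line of (\ref{div}) contributes $O(p)$. When $S_i$ is differentiated using (\ref{hess}), the sums of $\xi_kI$ and $R_k$ also contribute $O(p)$. Therefore
\[
E\zeta_i\zeta_j=\sum_{k\le n_i}E(\varphi_k^\top v_i)(\varphi_k^\top v_j)+O(p).
\]
Summing over all pairs gives
\begin{equation}\label{second}
E\Big(\sum_i\zeta_i\Big)^2=\sum_kE\Big(\varphi_k^\top\sum_{i\ge i(k)}v_i\Big)^2+O_K(p).
\end{equation}

Put $t=\chi(|\omega_\iota|^2)$ and $Y^*=(1-t)Y_{\iota-1}+tY_\iota$. The cutoff equals one before $\iota$, so the inner sum telescopes to $\one\{i(k)\le\iota\}(Y_{i(k)-1}-Y^*)$. This vector is orthogonal to $\theta$ and $V_{i(k)-1}$, so we may replace $\varphi_k$ by $\tilde\varphi_k$. It is also a combination, with bounded coefficients, of the three residuals in (\ref{orth}). Hence (\ref{second}) is at most $CnK^{-1/2}+O_K(p)$.

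Since $v_i^\top S_i'=v_i^\top S_i$, summation by parts gives
\[
Y^{*\top}S_\iota'=-\sum_iv_i^\top S_i+\sum_k\one\{i(k)\le\iota\}\,Y_{i(k)-1}^\top\tilde\varphi_k .
\]
The last sum is a martingale for $\sigma(\theta,Z_{\le k})$. By (\ref{orth}), its second moment is at most $CnK^{-1/2}$. Define
\[
D=Y_\iota^\top S_\iota'/p+J_\iota-r^{-2},\qquad D'=Y_{\iota-1}^\top S_\iota'/p+J_{\iota-1}-r^{-2}.
\]
Substituting $v_i^\top S_i=\zeta_i-\dv v_i$ and using (\ref{div}), we obtain
\[
E|(1-t)D'+tD|\le CK^{-1/4}+o(1).
\]
The function $\chi^2$ is also an admissible cutoff, so the same bound holds with $t^2$ in place of $t$. Now
\[
tD=(1+t)\{(1-t)D'+tD\}-\{(1-t^2)D'+t^2D\},
\]
and thus $E|tD|\le CK^{-1/4}+o(1)$. Choosing $\chi$ with $\chi(x)\ge x/r^2$ proves (\ref{radial}).

\medskip
\noindent\emph{Step 4: the radial score is bounded by the information.} Let $\Pi_i$ be the projection onto the tangent space of $\mathbb S_i$ at $\theta$. The Laplacian of that sphere is
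\[
\mathcal LH=\tr(\Pi_i\nabla^2H)-(p-i-1)Y_i^\top\nabla H .
\]
Take $H=\log L_i$. Because $Y_i^\top\theta=1$, equation (\ref{hess}) gives
\[
\mathcal L\log L_i=-(p-i-1)Y_i^\top S_i'+\tr\Big(\Pi_i\sum_{k\le n_i}R_k\Big)-\sum_{k\le n_i}|\Pi_i\varphi_k|^2 .
\]
Integration by parts shows that $E(\mathcal L\log L_i\mid\F_i)=-E(|\Pi_iS_i|^2\mid\F_i)\le0$. Also $|\Pi_i\varphi_k|\le|\tilde\varphi_k|$ for $k\le n_i$, since $\Pi_i$ annihilates $\theta$ and $V_i$. Consequently,
\begin{equation}\label{lap}
-(p-i-1)E(\omega_i^\top S_i'\mid\F_i)\le|\omega_i|^2\,E\Big(\sum_{k\le n_i}|\tilde\varphi_k|^2+\sqrt p\,\Big\|\sum_{k\le n_i}R_k\Big\|_F\ \Big|\ \F_i\Big).
\end{equation}
The last term has expectation $O(p^{3/2})$. By (\ref{lam}), (\ref{use}) and Doob's inequality for the centered sums of $|\tilde\varphi_k|^2$,
\begin{equation}\label{energy}
E\max_i\Big(p^{-2}\sum_{k\le n_i}|\tilde\varphi_k|^2-\mathcal A_i\Big)_+\le CK^{-1/2}+o(1).
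\end{equation}
Multiply (\ref{lap}) by $p^{-2}$ and by the indicator of $\mathcal B\cap\{\iota=i\}\in\F_i$. Take expectations and sum over $i$. With (\ref{radial}) and (\ref{energy}), this gives
\[
E\,\one_{\mathcal B}\{1-|\omega_\iota|^2(r^{-2}+\mathcal A_\iota)\}\le CK^{-1/4}+o(1).
\]
On $\mathcal B$ the expression in braces is at least $\eta/M$. Hence $\Pr(\mathcal B)\le CK^{-1/4}+o(1)$.

\medskip
\noindent\emph{Step 5: conclusion.} Let $J^\eta$ solve $J'=\Psi(1/J)$ with $J(0)=r^{-2}+\eta$. The right-hand side is nondecreasing in $J$. Outside $\mathcal B$, induction therefore gives $J_i\le J^\eta(n_i/p^2)\le J^\eta(\tau)$ for all $i$.

By (\ref{lam}), some $i\in(K,2K]$ has $E\lambda_i\le r^2/K$. Every estimator is $\F_i^-$-measurable, and after projection we may assume $|\hat\theta|\le r$. Then
\[
|\hat\theta-\theta|^2\ge|\omega_{i-1}|^2-2\hat\theta^\top\omega_{i-1},\qquad E(\hat\theta^\top\omega_{i-1})^2\le r^4/K .
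\]
It follows that $\Pr\{|\hat\theta-\theta|^2\le1/J^\eta(\tau)-\eta\}\le CK^{-1/4}+o(1)$. Let $p\to\infty$ and then $K\to\infty$. Since $1/J^\eta(\tau)\to\Delta(\tau)$ as $\eta\to0$, part (a) follows. Part (b) follows from (a) and Theorem~\ref{alg}, because the loss of our estimator is bounded.

For the lower bound in (c), repeat the proof with $\mathcal A_i=n_i\Psi(r^2)/p^2$. In Step~4, use $|\Pi_i\varphi_k|\le|\varphi_k-\xi_k\theta|$. The channels depend only on $Z_0$, so Lemma~\ref{dec} applies given $Z_0$, with $V=\{0\}$ and $\gamma=r^2/p$. This proves (\ref{energy}) with $\varphi_k-\xi_k\theta$ in place of $\tilde\varphi_k$. Steps 1--3 are unchanged, and Step~5 applies with $J^\eta(\tau)=r^{-2}+\eta+\tau\Psi(r^2)$. The upper bound is Theorem~\ref{alg} with $K=1$. \qed

\section{Proof of Theorem \ref{sparse}}\label{s4}

Put $\lambda^2=\sigma_0^2p/(\kappa_0n)$, so that $s\lambda^2\to0$. We must show that $\mathcal R_{n,p,s}/(s\lambda^2)\to C_*$. For nonnegative coefficients, restrict $a$ to be nonnegative throughout.

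\subsection{The stopping problem}

For a finitely supported law $\nu$ on $\R\setminus\{0\}$, put $G_\nu(w,t)=\int a^2e^{aw-a^2t/2}\,d\nu(a)$. If $E_0T<\infty$, a change of measure gives $\int a^2P_a(T<\infty)\,d\nu=E_0G_\nu(W_T,T)$.

The laws of $(W_T,T)$ with $E_0T\le1$ form a convex set. This set is tight because $E_0W_T^2=E_0T$. It is weakly closed by the compactness of randomized stopping times (Baxter and Chacon, 1977). The functional $E_0G_\nu(W_T,T)$ is affine in $\nu$, and is affine and lower semicontinuous in the law. The minimax theorem of Fan (1953) therefore gives
\begin{equation}\label{dual}
C_*=\sup_\nu\ \inf_{E_0T\le1}E_0G_\nu(W_T,T).
\end{equation}

Jensen's inequality gives $P_a(T<\infty)\ge e^{-a^2/2}$ when $E_0T\le1$. Taking $a=\sqrt2$ shows that the value is at least $2/e$. The first time $T$ at which $W_t=(t-1)/\sqrt2$ has $E_0T=1$ and $P_a(T<\infty)=\min(1,e^{1-\sqrt2a})$. Since $\sup_{a\ge0}a^2e^{1-\sqrt2a}=2/e$, the value for nonnegative $a$ is exactly $2/e$. The maximum of this stopping time and its mirror image has mean at most $2$ and handles both signs. Brownian scaling then gives $C_*\le4/e$.

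\subsection{The lower bound}

We isolate one coordinate, as in the direct-sum argument of Braverman et al.\ (2016). Fix $\nu$ and $\eta\in(0,1)$, and put $\rho=(1-\eta)s/p$. Independently for each $j$, let $\theta_j/\lambda$ be drawn from $\nu$ with probability $\rho$ and be zero otherwise. Condition this prior on $\|\theta\|_0\le s$. Take the noise variance to be $\sigma_\theta^2=\sigma_0^2-|\theta|^2$, which tends to $\sigma_0^2$ uniformly. For large $n$ the prior is supported on our class.

Let $J$ be a uniform index and put $\hat a=\hat\theta_J/\lambda$. The event $\|\theta_{-J}\|_0<s$ has probability tending to one. Given this event, $\theta_J$ has its unconditioned law and is independent of $(J,\theta_{-J})$. Let $\mathbb P_a$ be the law of $(J,\theta_{-J},Z_{\le n})$ given this event and $\theta_J=a\lambda$. The Bayes risk divided by $s\lambda^2$ is at least
\begin{equation}\label{bayes}
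\{1-\eta-o(1)\}\Big\{\int\mathbb E_a(\hat a-a)^2\,d\nu(a)+\frac{1-\rho}\rho\,\mathbb E_0\hat a^2\Big\}.
\end{equation}
We may work along a subsequence on which this is bounded. Since $\rho\to0$, we then have $\hat a\to0$ in $\mathbb P_0$-probability. With $L_a=d\mathbb P_a/d\mathbb P_0$, it follows that for every fixed $M$,
\begin{equation}\label{trunc}
\int\mathbb E_a(\hat a-a)^2\,d\nu\ge\mathbb E_0\min\Big(\int a^2L_a\,d\nu,\ M\Big)-o(1).
\end{equation}

We next expand $L_a$. Suppose $\theta_j=0$, and put $\xi=(y-\theta^\top x)/\sigma_\theta$. Changing $\theta_j$ to $a\lambda$, and adjusting the noise variance accordingly, keeps $\xi$ standard normal and gives it correlation $a\lambda/\sigma_\theta$ with $x_j$. By Mehler's formula, the likelihood ratio of one observation is
\[
1+\frac{a\lambda}{\sigma_\theta}x_j\xi+\sum_{m\ge2}\Big(\frac{a\lambda}{\sigma_\theta}\Big)^m\frac{\mathrm{He}_m(x_j)\mathrm{He}_m(\xi)}{m!}.
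\]
The remainders are orthogonal for different $j$, and each has squared norm $O(\lambda^4)$. Taking conditional expectations given the messages yields $L_a=\prod_k(1+au_k+w_{k,a})$. Here $u_k$ and $w_{k,a}$ are martingale differences under $\mathbb P_0$, and $u_k$ is $\lambda/\sigma_\theta$ times coordinate $J$ of $E_\theta(x_k\xi_k\mid Z_{\le k})$.

The law $\mathbb P_0$ is obtained by conditioning on an event of probability $1-o(1)$. We may therefore bound its expectations by averaging over a uniform $J$. The definition of $\kappa_0$ and Lemma~\ref{mom} give
\[
\sum_k\mathbb E_0u_k^2\le\{1+o(1)\}\frac{n\lambda^2\kappa_0}{p\sigma_0^2}=1+o(1),\qquad
\sum_k\mathbb E_0(u_k^4+w_{k,a}^2)\le\frac{Cn\lambda^4}p\to0 .
\]
A Taylor expansion now gives $\log L_a=a\sum_ku_k-\frac12a^2\sum_ku_k^2+o_P(1)$.

We apply the Skorokhod embedding for martingales (Hall and Heyde, 1980, Theorem~A.1). It realizes the $u_k$ as increments of a Brownian motion between successive stopping times. The durations $t_k$ are such that $t_k-u_k^2$ are martingale differences and $Et_k^2\le CEu_k^4$. Thus $T=\sum_kt_k$ satisfies $W_T=\sum_ku_k$, $ET\le1+o(1)$ and $E(T-\sum_ku_k^2)^2\to0$. By tightness and continuity, the right-hand side of (\ref{trunc}) equals $E_0\min\{G_\nu(W_T,T),M\}+o(1)$.

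It remains to remove the truncation. From any state, the time until all the exponentials in $G_\nu$ are at most half their current values has the same finite mean. If $G_\nu(W_T,T)>M$, wait for $\lceil\log_2\{G_\nu(W_T,T)/M\}\rceil$ such halvings. This defines $T'$ with $G_\nu(W_{T'},T')\le\min\{G_\nu(W_T,T),M\}$. Since $E_0G_\nu(W_T,T)\le\int a^2d\nu$, we have $E_0T'\le1+C/M+o(1)$. Stopping at time zero with probability $C/M+o(1)$ restores the constraint $E_0T'\le1$, at a cost of the same order. Hence
\[
\int\mathbb E_a(\hat a-a)^2\,d\nu\ge\inf_{E_0T\le1}E_0G_\nu(W_T,T)-C/M-o(1).
\]
Insert this in (\ref{bayes}), let $M\to\infty$ and $\eta\to0$, and use (\ref{dual}).

\subsection{The upper bound}

We first describe two elementary subroutines. Both use $y^\circ=y+\sigma_0N$, with fresh noise, whose variance $v$ lies in $[\sigma_0^2,2\sigma_0^2+r^2]$. A user can release a bounded unbiased version of $\cos y^\circ$ or of $\sign(x_jy^\circ)$. Their means are $e^{-v/2}$ and $(2/\pi)\arcsin(\theta_j/\sqrt v)$.

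\medskip
\noindent\emph{Estimation.} Take a set $\mathcal J$ of at most $16s$ coordinates and $n'\ge Cs$ users. Half of them estimate $v$, and the estimate is clipped to its known range. The others are divided equally over $\mathcal J$ and produce sign averages $\bar z_j$. Put $\hat\theta_j=\sqrt{\hat v}\sin(\pi\bar z_j/2)$ on $\mathcal J$, and zero elsewhere. By Lipschitz continuity,
\begin{equation}\label{est}
E|\hat\theta-\theta|^2\le|\theta_{-\mathcal J}|^2+Cs^2/n' .
\end{equation}

\noindent\emph{Screening.} Take $m$ coordinates and $n'\ge8m$ users. We use median elimination (Even-Dar et al., 2006). In round $l=0,1,\dots$, give each of the $m_l$ remaining coordinates $\lceil(3/2)^ln'/(16m)\rceil$ users. Keep the $\lceil m_l/2\rceil$ coordinates with the largest absolute sign averages. Stop when at most $8s$ remain. This uses at most $n'$ users.

Let $z_j$ be the mean sign for a nonzero coordinate $j$, so that $|z_j|\ge c|\theta_j|$. This coordinate is lost in round $l$ only if its absolute average is at most $|z_j|/2$, or if at least $m_l/4$ null coordinates have absolute average at least $|z_j|/2$. By the Hoeffding and Markov inequalities, these events have probability at most $C\exp\{-c(3/2)^l\theta_j^2n'/m\}$. Summing over $l$, and noting that the resulting bound is trivial when its exponent is bounded, we get
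\begin{equation}\label{screen}
\Pr(j\text{ is lost})\le C\exp(-c\,\theta_j^2n'/m).
\end{equation}

Fix a small $\eta>0$. The protocol has three stages. All limits below are uniform over the parameter class.

\medskip
\noindent\emph{Stage 1.} Screen all coordinates with $\eta n$ users, obtaining $\mathcal J_0$. Estimate on $\mathcal J_0$ with $\eta n$ further users, obtaining $b$. By (\ref{est}) and (\ref{screen}), $E|b-\theta|^2\le Csp/(\eta n)\to0$. Also, there is $A=A(\eta)$ such that
\begin{equation}\label{large}
\theta_j^2\Pr(j\notin\mathcal J_0)\le\eta\lambda^2\qquad\text{whenever }|\theta_j|>A\lambda .
\end{equation}
Another $\eta n$ users estimate the variance of $y-b^\top x$ from cosines. Later users can then add Gaussian noise to this residual to form $y'$, with conditional variance $\sigma_0^2+o_P(1)$.

For every block $B$ disjoint from $\mathcal J_0$, the variable $y'$ is $\theta_B^\top x_B$ plus independent Gaussian noise. On an event of probability $1-o(1)$, we have $|\theta_B|\le|b-\theta|\to0$, and the variance of this noise tends to $\sigma_0^2$, uniformly in $B$. Apply Lemma~\ref{block} to the $\N(u,\sigma_0^2/2)$ density, with $\alpha_0=0$ and $\beta_0^2=\sigma_0^2/2$. It provides a channel on $(x_B,y')$, with some block size $d$, for $\psi=(1-\eta)\kappa_0/\sigma_0^2$.

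\medskip
\noindent\emph{Stage 2.} Choose $T$ within $\eta$ of the infimum in (\ref{cstar}), and round it up to a multiple of $\eta$. Fix a large multiple $H$ of $\eta$. The ideal rule observes until $\min(T,H)$ and discards the coordinate if $T\le H$.

The Brownian bridges between grid points have a law free of $a$. The rule is therefore equivalent to discarding at each grid point with a probability that is a function of the increments seen so far. Approximate these functions in Gaussian $L^1$ by continuous ones. The likelihood ratios on $[0,H]$ are bounded in $L^2$ for $|a|\le A$, so we can ensure that
\[
\sup_{|a|\le A}a^2P_a(\text{discard})\le C_*+2\eta,\quad E_0(\text{time})\le1+2\eta,\quad P_0(\text{survive})\le2/H .
\]

Run this rule for all $j\notin\mathcal J_0$, in $H/\eta$ rounds. In each round, group the active coordinates into blocks of size $d$, with padding, and give each block $\lceil d\eta/(\psi\lambda^2)\rceil$ users. Use $\eta\bar Z_j/\lambda$ as the next increment for coordinate $j$. By Lemma~\ref{block} and Lindeberg's theorem, its conditional law approaches $\N(\eta\theta_j/\lambda,\eta)$, uniformly over the past and over $|\theta_j|\le A\lambda$. The increments of any two such coordinates are asymptotically independent.

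Induction over the rounds shows that the outcomes for any one or two such coordinates approach those of independent copies of the rule. In particular,
\begin{equation}\label{small}
\theta_j^2\Pr(j\text{ is discarded})\le\{C_*+2\eta+o(1)\}\lambda^2\qquad\text{whenever }|\theta_j|\le A\lambda .
\end{equation}
There are only $s=o(p)$ nonzero coordinates. By Chebyshev's inequality, with probability tending to one the total time is at most $(1+3\eta)p$ and at most $3p/H$ coordinates survive. The stage then uses at most $(1+C\eta)n$ users. If either limit would be exceeded, discard all active coordinates. This event has probability $o(1)$, so (\ref{small}) still holds.

\medskip
\noindent\emph{Stage 3.} Screen the survivors with $\eta n$ users, obtaining $\mathcal J_1$. By (\ref{screen}), each $j$ satisfies $\theta_j^2\Pr(j\text{ is lost here})\le C\lambda^2/(\eta H)$. This is at most $\eta\lambda^2$ if $H$ was chosen large enough. Finally, estimate on $\mathcal J_0\cup\mathcal J_1$ with $\eta n$ users. By (\ref{est}), (\ref{large}) and (\ref{small}), the risk is at most
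\[
\{C_*+3\eta+o(1)\}s\lambda^2+Cs^2/(\eta n).
\]
The last term is $o(s\lambda^2)$ because $s/p\to0$. The protocol uses at most $(1+C\eta)n$ users in total. Replacing $n$ by $n/(1+C\eta)$ and letting $\eta\to0$ completes the proof. \qed

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Acharya, J., C. L. Canonne, Z. Sun and H. Tyagi (2022). The role of interactivity in structured estimation. \emph{COLT}. arXiv:2203.06870.

Arias-Castro, E., E. J. Cand\`es and M. A. Davenport (2013). On the fundamental limits of adaptive sensing. \emph{IEEE Trans. Inform. Theory} 59.

Asi, H., V. Feldman and K. Talwar (2022). Optimal algorithms for mean estimation under local differential privacy. \emph{ICML}.

Barbier, J., F. Krzakala, N. Macris, L. Miolane and L. Zdeborov\'a (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{PNAS} 116.

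Barnes, L. P., W.-N. Chen and A. \"Ozg\"ur (2020). Fisher information under local differential privacy. arXiv:2005.10783.

Baxter, J. R. and R. V. Chacon (1977). Compactness of stopping times. \emph{Z. Wahrsch. Verw. Gebiete} 40.

Bombari, S., J. Luo, I. Seroussi and M. Mondelli (2025). High-dimensional private linear regression with optimal rates. arXiv:2505.16329.

Braverman, M., A. Garg, T. Ma, H. L. Nguyen and D. P. Woodruff (2016). Communication lower bounds for statistical estimation problems via a distributed data processing inequality. \emph{STOC}.

Celentano, M., A. Montanari and Y. Wu (2020). The estimation error of general first order methods. \emph{COLT}.

Diakonikolas, I., D. M. Kane and A. Stewart (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}.

Dong, J., A. Roth and W. J. Su (2022). Gaussian differential privacy. \emph{J. R. Stat. Soc. B} 84.

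Duchi, J. C., M. I. Jordan and M. J. Wainwright (2018). Minimax optimal procedures for locally private estimation. \emph{J. Amer. Statist. Assoc.} 113.

Duchi, J. C. and R. Rogers (2019). Lower bounds for locally private estimation via communication complexity. \emph{COLT}.

Dwork, C., P. Tankala and L. Zhang (2024). Differentially private learning beyond the classical dimensionality regime. arXiv:2411.13682.

Even-Dar, E., S. Mannor and Y. Mansour (2006). Action elimination and stopping conditions for the multi-armed bandit and reinforcement learning problems. \emph{J. Mach. Learn. Res.} 7.

Fan, K. (1953). Minimax theorems. \emph{PNAS} 39.

Hall, P. and C. C. Heyde (1980). \emph{Martingale Limit Theory and Its Application}. Academic Press.

Haupt, J., R. Castro and R. Nowak (2011). Distilled sensing: adaptive sampling for sparse detection and estimation. \emph{IEEE Trans. Inform. Theory} 57.

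Kalinin, N. P. and L. Steinberger (2024). Efficient estimation of a Gaussian mean with local differential privacy. arXiv:2402.04840.

Kinouchi, O. and N. Caticha (1992). Optimal generalization in perceptrons. \emph{J. Phys. A} 25.

Malloy, M. L. and R. Nowak (2014). Sequential testing for sparse recovery. \emph{IEEE Trans. Inform. Theory} 60.

Opper, M. (1996). On-line versus off-line learning from random examples: general results. \emph{Phys. Rev. Lett.} 77.

Steinberger, L. (2024). Efficiency in local differential privacy. \emph{Ann. Statist.} 52.

Wang, D. and J. Xu (2019). On sparse linear regression in the local differential privacy model. \emph{ICML}.

Xie, J., E. Shi, B. Jiang, L. Kong and X. He (2025). Online differentially private inference in stochastic gradient descent. arXiv:2505.08227.

Zhang, Y., J. Tuo, M. Ding, Y. Ma and D. Wang (2026). On the limits of sparse linear model with shuffled differential privacy. arXiv:2610.32822.

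Zhu, L., M. Ding, V. Aggarwal, J. Xu and D. Wang (2024). Improved analysis of sparse linear regression in local differential privacy model. \emph{ICLR}. arXiv:2310.07367.

\endgroup
\end{document}
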